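\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\ep}{\epsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[An Airy law for Fisher-KPP fronts]{An Airy law for Fisher-KPP fronts: from Bramson's delay to the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behaviour of the solutions of
\[
u_t=\Delta u^m+u(1-u)\quad\text{in }\R^N\times(0,\infty)
\]
with bounded, nonnegative, compactly supported data, \emph{uniformly with respect to} $m\in[1,M]$. No symmetry is assumed. The solution approaches the wavefront of minimal speed $c_m$, placed in the direction $\theta$ at the distance
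\[
c_mt-(N-1)\kappa_m\log t+\log\Big(2\sqrt\pi\,(m-1)\sum_{k\ge1}e^{-(a_k-a_1)(m-1)^{2/3}t}\Big)+s_m(\theta).
\]
Here the $-a_k$ are the zeros of the Airy function, and $s$ is continuous on $[1,M]\times\Sp$. This formula contains the Bramson--G\"artner delay of linear diffusion and the Du--Quir\'os--Zhou delay of porous medium diffusion. It shows that one turns into the other at times of order $(m-1)^{-2/3}$, following the Laplace transform of the area under a Brownian excursion. The free boundary reaches its asymptotic position later, at times of order $(m-1)^{-1}$.
\end{abstract}

\maketitle

\noindent 2020 \textit{Mathematics Subject Classification.} 35K57, 35K65, 35B40, 35C07.

\section{Introduction}

This paper locates, up to an error that vanishes as $t\to\infty$, the front of the solution $u_m$ of
\begin{equation}\label{eq:main}
u_t=\Delta u^m+u(1-u)\quad\text{in }\R^N\times(0,\infty),\qquad u(\cdot,0)=u_0,
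\end{equation}
simultaneously for all exponents $m\ge1$ in a bounded range. The dimension $N\ge1$ is arbitrary. The datum $u_0\not\equiv0$ is a fixed bounded nonnegative function supported in a ball $B_{R_0}$. Solutions are understood in the weak sense; see \cite{dPV,DQZ} for well-posedness and the comparison principle. We write $r=|x|$ and $\theta=x/|x|$.

Problem \eqref{eq:main} is the basic model for the invasion of empty space by a population. For $m=1$ it is the Fisher-KPP equation, whose solutions are positive. For $m>1$ dispersal is driven by crowding, and the population occupies a bounded region enclosed by a free boundary.

For each $m\geq 1$ there is a minimal speed $c_m>0$ for which the one-dimensional equation has a wavefront $\Phi_m(x-c_mt)$ decreasing from $1$ to $0$; see \cite{dPV,GK}. We normalize it by $\Phi_m(0)=1/2$ and put $b_m=\sup\{\Phi_m>0\}$. For $m>1$ we have $b_m<\infty$, and $c_m$ is the only speed whose wavefront has this property. For $m=1$ we have $c_1=2$, $b_1=\infty$, and
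\begin{equation}\label{eq:tail1}
\Phi_1(z)=(A_0z+A_0')e^{-z}+O(e^{-3z/2})\quad\text{as }z\to\infty,\qquad A_0>0,
\end{equation}
an expansion that may be differentiated. Solutions of \eqref{eq:main} spread at speed $c_m$ \cite{AW,AuV}.

Finer results come from two separate theories. For $m=1$, the work of Bramson \cite{Br}, G\"artner \cite{Ga}, and Roquejoffre, Rossi and Roussier-Michon \cite{RRR} places the front at
\begin{equation}\label{eq:old1}
r=2t-\tfrac{N+2}{2}\log t+s(\theta)+o(1).
\end{equation}
For fixed $m>1$ and radial data, Du, Quir\'os and Zhou \cite{DQZ} place it at
\begin{equation}\label{eq:old2}
r=c_mt-(N-1)\kappa_m\log t+r_0+o(1),
\end{equation}
with the constant $\kappa_m>0$ given in \eqref{eq:kappa} below. For nonradial data they obtain \eqref{eq:old2} up to a bounded error. Related results are in \cite{Bi} for one dimension, in \cite{Gz} for other reactions, and in \cite{He} for the regularity of the free boundary.

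The two formulas do not match as $m\to1$. We will see that $\kappa_m\to\kappa_1:=1/2$, so Bramson's term $\frac32\log t$ is absent from \eqref{eq:old2}, however close $m$ is to $1$. The limits $t\to\infty$ and $m\to1$ do not commute, and neither formula locates the front when the diffusion is only slightly nonlinear. Our purpose is to give one formula that holds in all regimes.

The following heuristic argument indicates what to expect. Let $\ep=m-1$ be small and $N=1$. At a distance $\xi$ ahead of the front we have $u=e^{-\xi}f$ with $f$ slowly varying, so the diffusivity $mu^{\ep}$ is close to $1-\ep\xi$. This leads to
\[
f_t\approx f_{\xi\xi}-\ep\,\xi f\quad(\xi>0),\qquad f(0,t)\approx0,
\]
where the boundary condition represents the absorption $-u^2$. The front should lie at $2t+\log f_\xi(0,t)$. The decay rates of this problem are $a_k\ep^{2/3}$, where $-a_1>-a_2>\cdots$ are the zeros of the Airy function $\Ai$. We therefore define
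\begin{equation}\label{eq:X}
\begin{gathered}
X_m(t)=c_mt-(N-1)\kappa_m\log t+\log P_m(t),\\
P_m(t)=2\sqrt\pi\,(m-1)\sum_{k\ge1}e^{-(a_k-a_1)(m-1)^{2/3}t}\quad(m>1),\qquad P_1(t)=t^{-3/2}.
\end{gathered}
\end{equation}
For fixed $t$, $P_m(t)\to P_1(t)$ as $m\to1$.

\begin{Theorem}\label{thm:main}
There is a continuous function $(m,\theta)\mapsto s_m(\theta)$ on $[1,\infty)\times\Sp$, Lipschitz in $\theta$, such that for every $M>1$,
\[
\lim_{t\to\infty}\ \sup_{1\le m\le M}\ \sup_{x\ne0}\Big|u_m(x,t)-\Phi_m\big(r-X_m(t)-s_m(\theta)\big)\Big|=0.
\]
\end{Theorem}

At $m=1$ this gives \eqref{eq:old1}. For a single $m>1$ it gives \eqref{eq:old2} without the symmetry assumption, which is the easier part of the proof. The main content is the uniformity down to $m=1$, together with the continuity of $s$ there.

To display the transition, let $R_m(\theta,t)$ be the largest $r$ such that $u_m(r\theta,t)=1/2$, and let $\mathcal A$ be the area under a standard Brownian excursion of unit length.

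\begin{Corollary}\label{cor}
The following statements hold uniformly in $\theta$.

{\rm(i)} If $m\to1^+$ and $t\to\infty$ with $t\,(m-1)\log(m-1)\to0$, then
\[
R_m(\theta,t)=2t-\frac{N+2}2\log t+\log\mathbb E\Big[e^{-\sqrt2\,(m-1)t^{3/2}\mathcal A}\Big]+s_1(\theta)+o(1).
\]

{\rm(ii)} As $m\to1^+$,
\[
\lim_{t\to\infty}\big[R_m(\theta,t)-c_mt+(N-1)\kappa_m\log t\big]=\log\big(2\sqrt\pi\,(m-1)\big)+s_1(\theta)+o(1).
\]
\end{Corollary}

Thus Bramson's delay accumulates until $t$ is of order $(m-1)^{-2/3}$ and then freezes. It survives in \eqref{eq:old2} as the divergent part of $r_0$. The transition function depends neither on $N$ nor on $u_0$.

The free boundary has its own, longer, time scale.

\begin{Theorem}\label{thm:fb}
For every $M>1$ and $\varrho>0$ there is $L$ such that, if $1<m\le M$ and $(m-1)t\ge L$, then
\[
\big|r-X_m(t)-s_m(\theta)-b_m\big|\le\varrho\quad\text{on }\partial\{u_m(\cdot,t)>0\}.
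\]
The time scale is optimal: if $m$ is close to $1$ and $1\le t\le\frac1{20(m-1)}$, the left-hand side is at least $\frac1{30(m-1)}$ on the whole free boundary.
\end{Theorem}

The closest earlier work on such transitions that we know of is that of Derrida \cite{De}. He computed crossover functions for the passage from pulled to pushed fronts caused by a change in the reaction term; there the equation ahead of the front stays the same. Airy zeros are known to enter the position of fronts in time-dependent media \cite{MZ}. The $\ep^{2/3}$ term in the expansion of $c_m$ is also known, through an equivalent semilinear problem studied by Popovi\'c and Kaper \cite{PK}. We derive it again because we need uniform estimates for the whole profile.

Our barriers follow the scheme of Fife and McLeod \cite{FM}, in the multiplicative form used in \cite{Bi,DQZ}. Our curvature corrector is a linearized version of the convective wavefronts of \cite{DQZ}. The identification of $s_1$ on the scale $\sqrt t$ follows \cite{NRR,RRR}. The new ingredient is a family of barriers in which the Airy heat kernel is placed inside the argument of the exact wavefront. It lets us follow the solution through the transition, and for all later times, with an arbitrarily small error.

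\medskip
\noindent\textsc{Organization of the paper.} Section \ref{s:waves} contains the uniform estimates for the wavefronts, and Section \ref{s:kernel} those for the Airy heat kernel. In Section \ref{s:barriers} we construct two pairs of barriers, one for times after the transition and one for times up to it. The main results are proved in Section \ref{s:conv}.

\section{Uniform estimates for the wavefronts}\label{s:waves}

We fix $M>1$, take $1\le m\le M$, and write
\[
\ep=m-1,\qquad \ell=\ep^{-1/3}\quad(\ell=\infty\text{ if }m=1).
\]
The index $m$ is often omitted. The letters $C$ and $c_0$ denote large and small positive constants, which may change from line to line and never depend on $m$.

On $(-\infty,b)$ define
\[
D=m\Phi^{\ep},\quad j=-\frac{(\Phi^m)'}{\Phi},\quad g=\frac{\Phi(1-\Phi)}{|\Phi'|},\quad B=2g-c,\quad\beta=c-g=\frac{c-B}2.
\]
Then $(\Phi^m)''=-\beta\Phi'$ and $D'=-\ep j$. For $m>1$, Darcy's law says that $j\to c$ as $z\to b$.

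We use the classical change of variable $p=\int_0^zD^{-1}$, which maps $(-\infty,b)$ onto $\R$. The function $U(p)=\Phi(z)$ satisfies
\[
U_{pp}+cU_p+FU=0,\qquad F=mU^\ep(1-U),\qquad j=-U_p/U,\qquad g=F/j.
\]
Put $\varphi=Ue^{cp/2}$, $Q=c^2/4-F$ and $v=j-c/2=-\varphi_p/\varphi$. Then
\begin{equation}\label{eq:ric}
\varphi_{pp}=Q\varphi,\qquad v_p=v^2-Q,\qquad B=-\frac{cv+2Q}{j}=-2v+\frac{2(v^2-Q)}j.
\end{equation}

\begin{Lemma}\label{lem:basic}
We have $c_0\le c\le2\sqrt m$, $|c-2|\le C\ell^{-2}$, $j\le c$, $g\le C$, and
\[
j\ge c_0\quad\text{on }[0,b),\qquad c_0(1-\Phi)\le|\Phi'|\le C(1-\Phi)\quad\text{on }(-\infty,0].
\]
In particular $\Phi$ tends exponentially to its limits, uniformly in $m$, and $D(0)/(c\ep)\le b\le C/\ep$. The maps $m\mapsto c_m$ and $m\mapsto\Phi_m\in L^\infty(\R)$ are continuous on $[1,M]$, and $b_m$ is continuous for $m>1$.
\end{Lemma}

\begin{proof}
For $m=1$ the estimates are classical, so let $m>1$. Since $j_p=j(j-c)+F$ and $j\to c$, we have $j<c$. As $v$ passes from $-c/2$ to $c/2$, $Q$ is nonpositive somewhere, so $c^2\le4m$.

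The function $Q$ first decreases and then increases to $c^2/4$. Let $p_1$ be its last zero. Then
\begin{equation}\label{eq:vQ}
v\ge\sqrt Q\quad\text{for }p\ge p_1.
\end{equation}
Indeed, if this failed at some $p'>p_1$, then by \eqref{eq:ric} $v$ could never cross the level $\max\{v(p'),0\}$ afterwards.

In the variable $\zeta=-\log U$ we have $jj_\zeta=j^2-cj+F\ge F-c^2/4$. Integrating over $1\le\zeta\le2$ and using $j<c$ gives $c\ge c_0$. Where $\zeta\ge1/2$ and $p\le p_1$ we have $F\ge c_0$, so $j_\zeta\ge c$ whenever $j\le c_0/(2c)$. With \eqref{eq:vQ}, this bounds $j$ from below for $\zeta\ge\log2$, that is, for $p\ge0$. Hence
\begin{equation}\label{eq:U}
\tfrac12e^{-cp}\le U\le e^{-c_0p}\quad\text{for }p\ge0.
\end{equation}
For $p\le0$ the orbit lies on the unstable manifold of the saddle $(U,U_p)=(1,0)$, which depends smoothly on $(c,m)$. This gives the estimate for $z\le0$. The bound for $g$ follows, and the bounds for $b$ follow from $D(0)=\ep\int_0^bj$.

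By \eqref{eq:U}, $F\ge1-C\ell^{-2}$ on $[\ell,2\ell]$. As $\varphi>0$, Sturm's comparison theorem yields $c^2/4\ge1-C\ell^{-2}$. Thus $|c-2|\le C\ell^{-2}$.

If $m_n\to m_0>1$ and $c_{m_n}\to\bar c$, the profiles converge to a wavefront of speed $\bar c$ that satisfies \eqref{eq:U}. This wavefront has $b=\int_0^\infty D\,dp<\infty$, so $\bar c=c_{m_0}$. Hence $c_m$ is continuous. The continuity of $\Phi_m$ and $b_m$ follows from that of the unstable manifold and from \eqref{eq:U}.
\end{proof}

Next we compare $B$ with its Airy counterpart. Let
\[
\psi(y)=\frac{\Ai(y-a_1)}{y\Ai'(-a_1)},\qquad B_0(z)=\frac2z+\frac2\ell(\log\psi)'\Big(\frac z\ell\Big).
\]
For $y\ge0$ the function $\psi$ is positive and bounded, $\psi(0)=1$, and
\begin{equation}\label{eq:psi}
|(\log\psi)'|\le C\min\{y,\sqrt y\},\qquad|(\log\psi)''|\le C.
\end{equation}

\begin{Lemma}\label{lem:airy}
For $1\le z<b$,
\begin{equation}\label{eq:Bbound}
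-\frac Cz-C\sqrt{\ep z}\le B\le\frac Cz-c_0\sqrt{\ep z},\qquad-\frac Cz\le j-\frac c2\le\frac Cz+C\sqrt{\ep z}.
\end{equation}
If $\ep$ is small, then moreover
\begin{gather}
c=2-a_1\ep^{2/3}+O(\ep|\log\ep|),\label{eq:speed}\\
|B(z)-B_0(z)|\le Cz^{-2}+C\ell^{-2}\big(\log\ell+(z/\ell)^{3/2}\big)\quad\text{for }1\le z<b.\label{eq:BB0}
\end{gather}
\end{Lemma}

\begin{proof}
For $m=1$ the terms containing $\ep$ or $\ell$ are absent, and the claims follow from \eqref{eq:tail1}. If $\ep$ is bounded below, then $b\le C$ and \eqref{eq:Bbound} is trivial. So let $\ep>0$ be small.

\textsc{Step 1.} By Lemma \ref{lem:basic} and \eqref{eq:U}, for $p\ge0$ we have
\[
|Q|\le C(e^{-c_0p}+\ell^{-2}+\ep p),\qquad\ep z\asymp\min\{\ep p,1\}.
\]
Also $Q\asymp\ep z$ for $p\ge K_0\ell$, if $K_0$ is a large constant. If $|Q|\le k^2$ on $[p/2,3p/2]$, then $|v(p)|\le k+2/p$, since otherwise the solution of $v_p=v^2-Q$ would blow up in that interval. Thus
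\begin{equation}\label{eq:v}
|v|\le C/p+C\sqrt{\ep p}.
\end{equation}
Together with $|v|\le c/2$, \eqref{eq:ric} and \eqref{eq:vQ}, this proves \eqref{eq:Bbound} and
\begin{equation}\label{eq:Bneg}
B\le-c_0\sqrt{\ep z}\quad\text{for }p\ge K_0\ell.
\end{equation}

\textsc{Step 2.} We claim that
\begin{equation}\label{eq:phi}
\varphi\asymp1+p\quad\text{on }[0,K_0\ell].
\end{equation}
The upper bound follows from Gronwall's lemma, because $\int_0^{K_0\ell}(1+p)|Q|\,dp\le C$. For $m=1$ we have $\varphi_p\to A_0>0$. We may therefore fix a large $p_0$ and a small $k_0>0$ such that, for all small $\ep$,
\[
\varphi_p(p_0)\ge A_0/2,\qquad\int_{p_0}^{k_0\ell}|Q|\varphi\,dp\le A_0/4.
\]
This gives the lower bound on $[0,k_0\ell]$, and \eqref{eq:v} extends it up to $K_0\ell$. Beyond that point $\varphi$ decreases. With $y=p/\ell$, we also get $|\log\varphi|\le C(\log\ell+y^{3/2})$ for all $p\ge0$.

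\textsc{Step 3.} We have $\zeta=cp/2-\log\varphi$ and $F=1-\ep\zeta+O(\ep+U+(\ep\zeta)^{3/2})$. Therefore
\[
Q=\ep p-a_1\ell^{-2}+\lambda+J,\qquad|J|\le C\big(e^{-c_0p}+\ep\log\ell+\ep y^{3/2}\big),
\]
where $\lambda=c^2/4-1+a_1\ell^{-2}$. The function $\varphi_0(p)=p\,\psi(p/\ell)$ solves $\varphi_0''=(\ep p-a_1\ell^{-2})\varphi_0$. The Wronskian
\[
\mathcal W=\varphi\varphi_0'-\varphi_p\varphi_0=\varphi\varphi_0\big(v+B_0(p)/2\big)
\]
satisfies $\mathcal W_p=-(\lambda+J)\varphi\varphi_0$, $\mathcal W(0)=1/2$ and $\mathcal W(\infty)=0$. By Step 2, $\int_0^\infty\varphi\varphi_0\asymp\ell^3$ and $\int_0^\infty|J|\varphi\varphi_0\le C\log\ell$. Hence $|\lambda|\le C\ep\log\ell$, which gives \eqref{eq:speed}.

Now integrate $\mathcal W_p$ from $0$ if $p\le K_0\ell$, and from $\infty$ otherwise. In the second case we use that $\varphi$ and $e^{p/\ell}\varphi_0$ decrease. We obtain
\[
|2v+B_0(p)|\le Cp^{-2}+C\ell^{-2}(\log\ell+y^{3/2}).
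\]
By Step 1, $v^2+|Q|$ obeys the same bound. By \eqref{eq:ric}, so does $|B-B_0(p)|$.

If $1\le z\le\ell^2$, then $|p-z|\le C\ep z^2$ and $|B_0'|\le C(z^{-2}+\ell^{-2})$, and \eqref{eq:BB0} follows. If $z\ge\ell^2$, then $\ell^{-2}(z/\ell)^{3/2}\ge\sqrt{\ep z}$, and \eqref{eq:BB0} follows from \eqref{eq:psi} and \eqref{eq:Bbound}.
\end{proof}

For $m>1$, the constant in \eqref{eq:old2} is
\begin{equation}\label{eq:kappa}
\kappa=\frac{\bar D}{c},\qquad\bar D=\frac{\int_\R D\varpi\,dp}{\int_\R\varpi\,dp},\qquad\varpi=U_p^2e^{cp}=j^2\varphi^2.
\end{equation}
This is the formula for the constant called $c^*$ in \cite[Section 2]{DQZ}, written in the variable $p$.

\begin{Lemma}\label{lem:chi}
The map $m\mapsto\kappa_m$ is continuous, and $|\kappa_m-1/2|\le C/\ell$. For $m>1$ there is a function $\chi$ on $(-\infty,b)$ such that
\[
D\chi''+B\chi'=D-\bar D,\qquad\chi(0)=0,\qquad|\chi'|+D|\chi''|\le C.
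\]
\end{Lemma}

\begin{proof}
For a suitable $K_0$, \eqref{eq:Bneg} and \eqref{eq:phi} hold for all $m\in(1,M]$; when $\ep$ is bounded below they follow directly from \eqref{eq:vQ} and \eqref{eq:U}. Note that $\varpi_p=B\varpi$ and $|D-1|\le C\ep(1+z_+)$. Consequently
\begin{align*}
|D-1|&\le C/\ell,&\textstyle\int_{-\infty}^p\varpi&\le C\ell\,\varpi(p)&&\text{for }p\le K_0\ell,\\
|D-1|+1/\ell&\le C|B|,&\textstyle\int_p^\infty|B|\varpi&=\varpi(p)&&\text{for }p\ge K_0\ell.
\end{align*}
Since $\varpi(K_0\ell)\le C\ell^2$ and $\int\varpi\ge c_0\ell^3$, we get $|\bar D-1|\le C/\ell$. Continuity at exponents larger than $1$ follows by dominated convergence.

Define $\chi$ by
\[
\frac{d\chi}{dz}=\frac1\varpi\int_{-\infty}^p(D-\bar D)\varpi=-\frac1\varpi\int_p^\infty(D-\bar D)\varpi.
\]
It solves the equation. The estimates above give $|\chi'|\le C$, and the equation then bounds $D\chi''$.
\end{proof}

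\section{The Airy heat kernel}\label{s:kernel}

Let $\cK$ be the fundamental solution of $\cK_\tau=\Delta\cK-|y|\cK$ in $\R^3$ with pole at the origin. It is radial, and we also regard it as a function of $y\ge0$. The eigenfunction expansion and the Feynman--Kac formula give
\begin{equation}\label{eq:K}
\cK(y,\tau)=\frac1{4\pi y}\sum_{k\ge1}e^{-a_k\tau}\frac{\Ai(y-a_k)}{\Ai'(-a_k)}=\frac{e^{-y^2/4\tau-\Theta(y,\tau)}}{(4\pi\tau)^{3/2}}.
\end{equation}
Here $e^{-\Theta}=\mathbb E\exp\big(-\int_0^\tau|\frac s\tau y+\sqrt2\,\mathsf b_s|\,ds\big)$, and $\mathsf b$ is a standard three-dimensional Brownian bridge of length $\tau$. Since $|\mathsf b|$ is a Brownian excursion, taking $y=0$ gives the classical formula for its area (see \cite{Ja}). In our notation,
\begin{equation}\label{eq:P}
P_m(t)=(4\pi)^{3/2}\ep\,e^{a_1\tau}\cK(0,\tau)=t^{-3/2}e^{a_1\tau}\,\mathbb E\big[e^{-\sqrt2\,\tau^{3/2}\mathcal A}\big],\qquad\tau=t/\ell^2.
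\end{equation}
Define
\[
H(y,\tau)=\frac{y^2}{4\tau}+\Theta(y,\tau)-\Theta(0,\tau)+\log\psi(y),\qquad h(\xi,t)=H\Big(\frac{\xi_+}\ell,\frac t{\ell^2}\Big).
\]
For $m=1$ put $h=\xi_+^2/4t$; this is the locally uniform limit of $h$ as $m\to1$. The function $Pe^{-h}$ is a multiple of $e^{a_1\tau}\cK/\psi$. Hence, with primes denoting $\xi$-derivatives,
\begin{equation}\label{eq:h}
\dot P/P-h_t+h''+B_0h'-h'^2=0\quad\text{for }\xi>0.
\end{equation}

\begin{Lemma}\label{lem:h}
{\rm(i)} Let $K\ge1$, $t\le K\ell^2$, $\xi>0$ and $Y=\xi/\sqrt t$. With constants depending on $K$,
\begin{gather*}
\Big|h'-\frac\xi{2t}\Big|\le\frac{C(1+Y)^{1/2}}{\sqrt t},\qquad|h'|\le\frac{C\xi}t,\qquad|h''|\le\frac{C(1+Y)}t,\\
\Big|\frac{\dot P}P\Big|\le\frac Ct,\qquad\Big|h_t+\frac{Y^2}{4t}\Big|\le\frac{C(1+Y)^{3/2}}t.
\end{gather*}

{\rm(ii)} $H\ge0$, and $\sup_{y\ge0}H(y,\tau)/(1+y^4)\to0$ as $\tau\to\infty$.
\end{Lemma}

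\begin{proof}
(i) The case $m=1$ is explicit. For $m>1$, the Feynman--Kac formula gives $|\nabla\Theta|\le\tau/2$. In $\R^3$, the derivatives $\Theta_i$ solve
\[
\partial_\tau\Theta_i=\Delta\Theta_i-(y/\tau+2\nabla\Theta)\cdot\nabla\Theta_i-\Theta_i/\tau+y_i/|y|,
\]
and the last two terms are bounded. Apply the interior gradient estimate on a parabolic cylinder of radius $\sqrt\tau/(2+2Y)$, where $Y=|y|/\sqrt\tau$. It gives $|\nabla^2\Theta|\le C(1+Y)$ for $\tau\le K$. With \eqref{eq:psi} and $h'(0,t)=0$, this proves the first three bounds. The last two follow from \eqref{eq:h}; for $\dot P/P$ we let $\xi\to0$.

(ii) By these bounds, $G=H_y$ satisfies $G\ge y/2\tau-Cy\ge0$ for small $\tau$. On compact intervals of $\tau$, it vanishes at $y=0$ and is positive for large $y$. It solves
\[
G_\tau=G_{yy}+(\mathsf a-2G)G_y+\mathsf a'G,\qquad\mathsf a=2/y+2(\log\psi)',
\]
and $\mathsf a'\le C$. The maximum principle gives $G\ge0$, so $H\ge0$.

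The standard bound $|\Ai(y-a_k)|\le Cy|\Ai'(-a_k)|$ and \eqref{eq:K} give
\[
4\pi e^{a_1\tau}\cK=\psi(y)+O(e^{-(a_2-a_1)\tau})\quad\text{for }\tau\ge1.
\]
As $\psi\ge e^{-Cy^{3/2}}$, it follows that $H\to0$ uniformly on $y\le\sqrt\tau$. For $y\ge\sqrt\tau\ge1$ we have $H\le y^2/4\tau+\tau y/2+C\le Cy^4/\sqrt\tau$.
\end{proof}

\section{Sub- and supersolutions}\label{s:barriers}

\subsection{Preliminaries}
We will use the following properties of the solutions.

\smallskip
(P1) $u_m\le1+Ce^{-t}$, and the positivity set of $u_m$ does not shrink. Both facts follow by comparison. Also $u_m\to1$ locally uniformly as $t\to\infty$ \cite{AW,AuV}.

\smallskip
(P2) The functions $u_m$, $1\le m\le M$, are uniformly equicontinuous for $t\ge t_0>0$. This follows from the H\"older estimates for the porous medium equation, which are stable as $m\to1$ \cite{DGV}. (On short time intervals $u_m$ lies between the solutions of $w_t=\Delta w^m\pm Cw$, and a change of variables removes the last term.) By uniqueness, $u_m\to u_{m_0}$ locally uniformly in $\R^N\times(0,\infty)$ as $m\to m_0\ge1$.

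\smallskip
(P3) Let $\Pi(u)=\frac m\ep(u^\ep-1)$ be the normalized pressure, and let $\Pi^{-1}(s)=(1+\ep s/m)_+^{1/\ep}$ for $s\in\R$. For $m=1$ these are $\log u$ and $e^s$. Where $u>0$, the equation reads
\begin{equation}\label{eq:pressure}
\Pi_t=mu^\ep\Delta\Pi+|\nabla\Pi|^2+mu^\ep(1-u).
\end{equation}
The last term is at most $m$. Comparison with affine pressures in all directions gives
\begin{equation}\label{eq:planar}
u_m\le\Pi^{-1}\big(C+(\lambda^2+m)t-\lambda(r-R_0)\big)\quad\text{for every }\lambda>0.
\end{equation}
We also note that $\Pi(\Phi(z))=\Pi(1/2)-\int_0^zj$ for $z<b$.

\smallskip
(P4) If $r\ge2R_0$ and $r'\ge r+2R_0|\theta-\theta'|$, then $u_m(r'\theta',t)\le u_m(r\theta,t)$. Indeed, the hyperplane bisecting these two points leaves $B_{R_0}$ on the side of $r\theta$, so we may compare $u_m$ with its reflection. This is the reflection argument of \cite{Jo}. It implies that $R_m(\cdot,t)$ is $2R_0$-Lipschitz for large $t$.

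\smallskip
Given a smooth function $\sigma$ on $\Sp$, let $d$ be a smooth function on $\R^N$ equal to $r-\sigma(\theta)$ for $r\ge1$. All our barriers have the form
\[
w=\gamma(t)\Phi(z),\qquad z=z(\xi,t),\qquad\xi=d(x)-\cX(t),
\]
with $\frac12\le\gamma\le2$, and with $z$ locally Lipschitz, increasing in $\xi$, and locally $C^{1,1}$ where $z<b$. The flux $\nabla w^m$ is continuous and vanishes on the free boundary of $w$. It is therefore enough to check the sign of $\mathcal Lw:=w_t-\Delta w^m-w(1-w)$ almost everywhere in $\{z<b\}$.

From $(\Phi^m)''=-\beta\Phi'$ and $\Phi=\Phi^2+g|\Phi'|$ we get
\begin{equation}\label{eq:L}
\begin{gathered}
\gamma^{-1}\mathcal Lw=\big(\gamma-1+\dot\gamma/\gamma\big)\Phi^2+|\Phi'|\,\cR,\\
\cR=\dot\cX z_\xi-z_t+\gamma^\ep\big(D\Delta_xz-\beta|\nabla_xz|^2\big)-g+g\dot\gamma/\gamma.
\end{gathered}
\end{equation}
Here and below $\Phi,D,g,B,\beta$ are evaluated at $z$, and $z_t$ is taken at fixed $\xi$.

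Write $z_\xi=1+q$, and note that $c(1+q)-\beta(1+q)^2-g=Bq-\beta q^2$. We have $|\nabla d|^2=1+O(r^{-2})$ and $\Delta d=(N-1)/r+O(r^{-2})$. So, for $r\ge ct/2$ and $t$ large depending on $\sigma$,
\begin{equation}\label{eq:R}
\begin{aligned}
\cR={}&\Big(\dot\cX-c+\frac{(N-1)D}r\Big)(1+q)-z_t+Dq_\xi+Bq-\beta q^2\\
&+O\Big(\big(\ep|\gamma-1|+t^{-3/2}\big)\big(1+q^2+D|q_\xi|\big)+|\dot\gamma|\Big),
\end{aligned}
\end{equation}
with a constant independent of $\sigma$. In what follows, upper signs refer to the supersolution $w^+$ and lower signs to the subsolution $w^-$. We write
\[
\xi_0=d(x)-X_m(t).
\]

\subsection{After the transition}
The next stability result is uniform in $m$.

\begin{Proposition}\label{prop:late}
For every $\varrho>0$ there are $\delta>0$ and $K\ge1$, and for every smooth $\sigma$ there is $T_\sigma$, with the following property. Let $1<m\le M$ and $t_1\ge\max\{K\ell^2,T_\sigma\}$. Suppose that
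\begin{equation}\label{eq:entry}
(1-\delta)\Phi\big(\xi_0+\delta+\delta(\xi_0/\ell)_+^4\big)\le u_m\le(1+\delta)\Phi(\xi_0-\delta)\quad\text{at }t=t_1.
\end{equation}
Then $|u_m-\Phi(\xi_0)|\le\varrho$ for $t\ge t_1$. Moreover, $|\xi_0-b|\le\varrho$ on the free boundary of $u_m$ for $t\ge\max\{2t_1,K/\ep\}$.
\end{Proposition}

\begin{proof}
We will choose, in this order, large constants $A,K_1,A_1$, a small $\delta$, and large $K$ and $T_\sigma$. Let $\nu=\frac14\min\{1,\ell^{-2}\}$, $y=\xi_+/\ell$, and
\begin{gather*}
\omega=2\delta e^{-\nu(t-t_1)},\qquad\mu=\nu\omega+t^{-3/2},\qquad\gamma=1\pm(\omega+t^{-3/2}),\\
\cX=ct-(N-1)\kappa\log t+\log(2\sqrt\pi\,\ep)\pm\Big(3\delta+A_1\int_{t_1}^t\mu\Big),\\
E=E_1+E_2,\qquad E_1=\omega y^2e^{A\sqrt{1+y}},\qquad E_2=\frac{A\ell^3}{t^2}\frac{y^2}{\sqrt{1+y}}.
\end{gather*}
Extend the corrector $\chi$ of Lemma \ref{lem:chi} by a constant beyond $b$, and define $z$ by
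\begin{equation}\label{eq:z}
z+\frac{(N-1)\chi(z)}{ct+z_+}=\xi+\eta,\qquad\eta=\begin{cases}-\log(1+E)&\text{for }w^+,\\ E&\text{for }w^-.\end{cases}
\end{equation}
The corrector term is $O(|z|/t)$, and it is bounded for $z\ge0$. For $y\le K_1$ the derivative $E'$ is small. For $y\ge K_1$ we have $E'/E\le CA/(\ell\sqrt y)$. Hence $1+q\ge1/2$ everywhere. Since $z=0$ at $\xi=0$, it follows that $z$ has the sign of $\xi$ and $|z|\ge|\xi|/2$. Also
\begin{equation}\label{eq:gam}
\pm(\gamma-1+\dot\gamma/\gamma)\ge t^{-3/2}/2.
\end{equation}

\textsc{Step 1: the corrector removes the curvature term.} Let $1+\varsigma$ be the $z$-derivative of the left-hand side of \eqref{eq:z}, and let $\mathfrak r=\min\{t^{-1},(|\xi|+|z|)t^{-2}\}$. Then
\[
1+q=\frac{1+\eta'}{1+\varsigma},\qquad q_\xi=\frac{\eta''-\varsigma_z(1+q)^2}{1+\varsigma},\qquad z_t=\frac{\eta_t+O(\mathfrak r)}{1+\varsigma}.
\]
By Lemma \ref{lem:chi}, $|\varsigma|+D|\varsigma_z|\le C/t$ and
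\[
D\varsigma_z+B\varsigma=\frac{(N-1)(D-\bar D)}{ct+z_+}+O(\mathfrak r+t^{-2}).
\]
Since $|\log\ep|\le C\log t$, we have $r=ct+\xi+O(\log t)$. So, for $r\ge ct/2$,
\[
\frac Dr-\frac{\bar D}{ct}-\frac{D-\bar D}{ct+z_+}=O(\mathfrak r+t^{-3/2}).
\]
In that region \eqref{eq:R} becomes
\begin{equation}\label{eq:R2}
\begin{aligned}
\cR={}&\pm A_1\mu(1+q)-\eta_t+D\eta''+B\eta'-\beta\eta'^2+O(\mu+\mathfrak r)\\
&+O\big((t^{-1}+\ep\omega)(|\eta_t|+|\eta'|+\eta'^2+|\eta''|)\big).
\end{aligned}
\end{equation}
The implied constants do not depend on $A,K_1,A_1$. Note that $t^{-1}+\ep\omega\le(K^{-1}+C\delta)\ell^{-2}$.

\textsc{Step 2: the region $y\ge K_1$.} By \eqref{eq:Bbound}, here $B\le-c_0\sqrt y/\ell$ and $\beta\ge c/2$. Put $\Gamma=\sqrt y\,E'/\ell$. Direct differentiation gives
\begin{equation}\label{eq:Gam}
BE'\le-c_0\Gamma,\qquad\Gamma\ge\frac1{\ell^2}\Big(\frac A3E_1+\frac{E_2}{\sqrt y}\Big),\qquad|E''|+\frac{E'^2}E\le\frac{CA}{K_1}\Gamma.
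\end{equation}
Let $\tau=t/\ell^2\ge K$. If $\sqrt y\le\tau/\sqrt A$, then $E_2/t\le\Gamma/\sqrt A$. Otherwise
\[
E_1\ge2\delta e^{(\sqrt A-1)\tau}y^2\ge y^2\ge E_2
\]
for large $K$, and so $E_2/t\le3\Gamma/A$. In both cases
\[
E/t+|E_t|\le CA^{-1/2}\Gamma.
\]
It follows that $\mathfrak r\le CA^{-1/2}\Gamma/(1+E)$. For $E\ge1$ this comes from $\mathfrak r\le1/t$. For $E\le1$ it comes from $\mathfrak r\le C\xi/t^2$ and $\Gamma\ge A\xi/(2t^2)$.

For $w^+$, the main part of \eqref{eq:R2} is
\[
-\eta_t+D\eta''+B\eta'-\beta\eta'^2=\frac{E_t-DE''-BE'}{1+E}+\frac{(D-\beta)E'^2}{(1+E)^2}.
\]
Therefore
\[
\cR\ge\Big(c_0-\frac C{\sqrt A}-\frac{CA}{K_1}-\frac CK-C\delta\Big)\frac\Gamma{1+E}+\Big(\frac{A_1}2-C\Big)\mu\ge0.
\]
For $w^-$ the same lower bound holds for $-\cR$. In that case the error containing $\eta'^2$ is absorbed by $-\beta\eta'^2$.

\textsc{Step 3: the other regions.} If $0\le\xi\le K_1\ell$, then $z\asymp\xi$ and $|B|\le C/(1+\xi)$. With constants depending on $A$ and $K_1$,
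\[
E'\le C\xi\mu,\qquad|E_t|+|E''|+E'^2+\mathfrak r\le C\mu.
\]
Hence $\pm\cR\ge0$ if $A_1$ is large.

If $\xi\le0$, then $\eta=0$. For $r\ge ct/2$ we get $\pm\cR\ge-C|z|/t^2$. For $r\le ct/2$, $\cR$ is bounded and $z\le-c_0t$. As $\Phi'$ decays exponentially, $\pm|\Phi'|\cR\ge-Ct^{-2}$ in both cases. This is compensated by \eqref{eq:gam}, because $\Phi\ge1/2$.

Thus $\pm\mathcal Lw^\pm\ge0$ in $\R^N\times(t_1,\infty)$.

\textsc{Step 4: comparison.} For large $K$ we have $|\log P_m-\log(2\sqrt\pi\,\ep)|\le\delta$ when $t\ge t_1$. So $\pm(\xi_0-\xi)\ge2\delta$ at $t=t_1$.

Consider that time, and first let $\xi\ge0$. Since $\ell\le\sqrt t$, for large $T_\sigma$ we have
\[
C\min\{\xi/t,1\}\le\delta+\log(1+\delta y^2).
\]
Also $E\ge2\delta(y^2+y^4)$. Hence \eqref{eq:z} gives $z\le\xi+\delta$ for $w^+$, and $z\ge\xi-\delta+\delta y^4$ for $w^-$. For $\xi\le0$ we have $|\Phi(z)-\Phi(\xi)|\le C/t$, while $|\gamma-1|\ge2\delta$. So \eqref{eq:entry} implies $w^-\le u_m\le w^+$ at $t=t_1$, and therefore for all $t\ge t_1$.

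For $t\ge t_1$ we have $|\xi-\xi_0|+|\gamma-1|\le C\delta$, and $z-\xi=O(\delta)$ on bounded sets of $\xi$. By Lemma \ref{lem:basic}, $|w^\pm-\Phi(\xi_0)|\le\varrho$ if $\delta$ is small.

Finally, let $t\ge\max\{2t_1,K/\ep\}$ and $0\le\xi\le b+1$. Then $y\le C\ell^2$, so
\[
E_1\le C\ell^4e^{(CA-c_0K)\ell},\qquad E_2\le CA/K^2,\qquad\xi/t\le C/K.
\]
Thus $|z-\xi|\le\delta$ for large $K$. Consequently $w^->0$ where $\xi<b-\delta$, and $w^+=0$ where $\xi\ge b+\delta$. This proves the last assertion.
\end{proof}

\subsection{Up to the transition}
Fix a smooth nondecreasing function $\Lambda$ with $\Lambda(\xi)=0$ for $\xi\le1$ and $\Lambda(\xi)=\log\xi$ for $\xi\ge2$.

\begin{Proposition}\label{prop:early}
For every $K\ge1$ there are $A_2,A_3,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, let $\sigma$ be smooth, and let $T$ be large, depending on $K,\delta,\sigma$. For $m\ge1$ with $K\ell^2\ge T$, define $w^\pm=\gamma\Phi(z)$ by
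\begin{gather*}
\omega=\delta(T/t)^{1/40},\qquad\gamma=1\pm A_2\omega,\qquad\cX=X_m\pm\big(\tfrac12\omega\log t+A_3(\delta-\omega)\big),\\
z=\xi+h(\xi,t)\mp\omega\big(\xi_+^2/t-\Lambda(\xi)\big).
\end{gather*}
Then, for $T\le t\le K\ell^2$, $w^-$ is a subsolution in $\R^N$, $w^+$ is a supersolution in $\{r<10t\}$, and
\begin{equation}\label{eq:lateral}
w^+\ge\Pi^{-1}(-24t+t^{3/4})\quad\text{on }\{r=10t\}.
\end{equation}
\end{Proposition}

\begin{proof}
Constants may now depend on $K$. We choose large constants $Z,A_2,A_3$ in this order, then $\delta_0$, and then $T$. We use throughout that
\[
\ell^{-2}\le K/t,\qquad\ep\le Ct^{-3/2},\qquad\omega\ge\delta t^{-1/40}.
\]
Let $Y=\xi_+/\sqrt t$. By Lemma \ref{lem:h}, $1+q\ge1/2$ everywhere, and $z\asymp\xi$ for $0\le\xi\le10t$.

\textsc{Step 1: the region $\xi\le Z$.} Here $|q|+|q_\xi|\le C\omega$. So \eqref{eq:R} gives $|\cR|\le C\omega$ if $r\ge ct/2$. If $r\le ct/2$, then $|\Phi'|\cR$ is exponentially small in $t$. Moreover $|\Phi'|\le C_Z\Phi^2$, and $\pm(\gamma-1+\dot\gamma/\gamma)\ge A_2\omega/2$. By \eqref{eq:L}, $\pm\mathcal Lw^\pm\ge0$ for large $A_2$. In the remaining regions it suffices to prove that $\pm\cR\ge0$.

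\textsc{Step 2: the region $Z\le\xi\le10t$.} Put
\[
V=Y^2-\log Y,\qquad W=1+Y^2+Y^{-2},
\]
so that $q=h'\mp\omega V_\xi$. By Section \ref{s:waves},
\[
|D-1|\le C\xi t^{-3/2},\qquad|\beta-1|\le C(\xi^{-1}+t^{-1/4}),\qquad|B_0(\xi)-2/\xi|\le C\sqrt{Y/t}.
\]
We claim that
\begin{equation}\label{eq:mis}
|B(z)-B_0(\xi)|\le C\big(\xi^{-3/2}+t^{-11/20}(1+Y)\big).
\end{equation}
If $Y\ge t^{1/10}$, both terms on the left are $O(\sqrt{Y/t})$ by \eqref{eq:Bbound}, which is enough. If $Y\le t^{1/10}$, we combine \eqref{eq:BB0} with $|z-\xi|\le C(Y^2+\log\xi)$ and $|B_0'|\le C(\xi^{-2}+t^{-1})$. This gives the stronger bound $C(\xi^{-3/2}+t^{-3/4})$.

By \eqref{eq:h}, the first line of \eqref{eq:R} equals $I_1\pm I_2-\beta\omega^2V_\xi^2$, where
\begin{align*}
I_1={}&\Big(\dot\cX-c+\frac{(N-1)D}r\Big)q+(N-1)\Big(\frac Dr-\frac\kappa t\Big)\\
&+(D-1)h''+\big(B(z)-B_0(\xi)\big)h'-(\beta-1)h'^2,\\
I_2={}&\frac{A_3\omega}{40t}+(\omega V)_t-\omega\big(DV_{\xi\xi}+(B-2\beta h')V_\xi\big).
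\end{align*}
We have $r=2t+\xi+O(\log t)$, $\kappa=\frac12+O(t^{-1/2})$ and $\dot\cX-c=O(t^{-1}\log t)$. Lemma \ref{lem:h} and \eqref{eq:mis} then give, term by term,
\[
|I_1|\le Ct^{-21/20}W.
\]
The same estimates show that
\[
B-2\beta h'=\frac2\xi-\frac\xi t+O\big(\xi^{-3/2}+t^{-1/2}(1+Y)^{1/2}+t^{-11/20}Y\big).
\]
Moreover,
\[
tV_t=\tfrac12-Y^2,\qquad tV_{\xi\xi}=2+Y^{-2},\qquad t\Big(\frac2\xi-\frac\xi t\Big)V_\xi=5-2Y^2-2Y^{-2}.
\]
Therefore, for large $Z$, $A_3$ and $T$,
\[
\frac t\omega I_2=\frac{A_3-V}{40}+Y^2+Y^{-2}-\frac{13}2+O\big((Z^{-1/2}+t^{-1/20})W+W^{3/4}\big)\ge\frac W2+\frac{A_3}{80}.
\]
Finally, $|\beta|\omega^2V_\xi^2\le C\delta\omega W/t$, and the second line of \eqref{eq:R} is $O(t^{-3/2}+A_2\omega/t)$. Altogether,
\[
\pm\cR\ge\frac\omega t\Big(\frac W2-C\delta W+\frac{A_3}{80}-CA_2\Big)-Ct^{-21/20}W\ge0.
\]
Steps 1 and 2 cover the set $\{r<10t\}$.

\textsc{Step 3: the region $\xi\ge10t$, for $w^-$.} Here $Y\ge\sqrt t$. By \eqref{eq:Bbound}, $B\le C/t$ and $\beta\ge1-C/t$. By Lemma \ref{lem:h},
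\[
q=\frac Y{2\sqrt t}\big(1+4\omega+O(t^{-1/4})\big),\qquad-z_t=\frac{Y^2}t\Big(\frac14+\frac{41}{40}\omega+O(t^{-1/4})\Big),
\]
and $|q_\xi|\le CY/t$. Hence
\[
\cR\le\frac{Y^2}t\Big(\frac14+\frac{41}{40}\omega-\frac{(1+4\omega)^2}4+Ct^{-1/4}\Big)\le0.
\]

\textsc{Step 4: the lateral boundary.} At $r=10t$ we have $\xi=8t+O(\log t)$. So $z=24t-64\omega t+O(t^{3/4})$, which is less than $b$ because $b\ge c_0t^{3/2}$. By \eqref{eq:Bbound}, $\int_0^zj\le z+Ct^{3/4}$. Thus $\Pi(w^+)\ge-24t+64\omega t-Ct^{3/4}$, which implies \eqref{eq:lateral}.
\end{proof}

For $t\le K\ell^2$, taking $\lambda=5$ in \eqref{eq:planar} gives
\begin{equation}\label{eq:far}
u_m\le\Pi^{-1}(C-12r/5)\quad\text{for }r\ge10t.
\end{equation}
By \eqref{eq:lateral}, the inequality $u_m\le w^+$ therefore holds automatically on $\{r=10t\}$.

\section{Convergence and some remarks}\label{s:conv}

The main results will follow from a statement that is local in the exponent.

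\begin{Proposition}\label{prop:local}
Let $m_0\ge1$ and $\varrho>0$. There are a smooth $\sigma$, a neighbourhood $I$ of $m_0$ in $[1,\infty)$, and $T_*$ such that, for all $m\in I$ and $t\ge T_*$,
\[
|u_m-\Phi_m(\xi_0)|\le\varrho\quad\text{in }\R^N.
\]
If also $(m-1)t\ge T_*$, then $|\xi_0-b_m|\le\varrho$ on the free boundary of $u_m$.
\end{Proposition}

In its proof we fix $M>m_0$ and take $\delta$ and $K$ from Proposition \ref{prop:late}.

\subsection{The case $m_0>1$}
It suffices to verify \eqref{eq:entry} at one large time, for all $m$ near $m_0$. We first work with $u=u_{m_0}$, and we use two results of \cite{DQZ}.

\smallskip
(a) By \cite[Theorem 1.1]{DQZ} and comparison with radial solutions, as $t\to\infty$,
\[
\Phi(r-X+C)-o(1)\le u\le\Phi(r-X-C)+o(1),\qquad u=0\ \text{ for }r\ge X+C.
\]

(b) By \cite[Theorem 5.1]{DQZ}, a solution of the one-dimensional equation on $\R\times\R$ that is nonincreasing in $x$ and lies between two translates of $\Phi(x-ct)$ is itself such a translate.

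\smallskip
We also need a blocking property. Given $\rho,S>0$, there is $\alpha>0$ such that, for all $m$ near $m_0$:
\begin{equation}\label{eq:block}
\begin{gathered}
\text{if }u_m\le\alpha\text{ in }B_\rho(x_0)\times[t_0,t_0+S]\text{ and }u_m(\cdot,t_0)=0\text{ in }B_\rho(x_0),\\
\text{then }u_m(x_0,t_0+S)=0.
\end{gathered}
\end{equation}
Indeed, for small $a>0$, the function $w$ given by $\frac m\ep w^\ep=a|x-x_0|^2e^{m(t-t_0)}$ is a supersolution on this time interval.

By (a), $R(\theta,t)-X(t)$ is bounded. Let $t_n\to\infty$ and $\theta_n\to\theta$. By (P2), a subsequence of $u(R(\theta_n,t_n)\theta_n+x,t_n+t)$ converges locally uniformly to an entire solution. By (P4), the limit depends on $x$ only through $x\cdot\theta$, and is nonincreasing in this variable. By (a) and (b), it equals $\Phi(x\cdot\theta-ct)$. It follows that
\[
\sup_x|u(x,t)-\Phi(r-R(\theta,t))|\to0.
\]
It also follows that, for large $t$, $u=0$ where $r\ge R(\theta,t)+b+\delta/4$. To see this, we may assume $r\le X+C$ and apply \eqref{eq:block} on $[t-S,t]$ with $\rho=\delta/8$. For large $S$, (a) shows that $u$ vanishes in the ball at time $t-S$. The limit wavefront vanishes in the whole cylinder, so $u$ is small there.

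By (P4) and the Arzel\`a--Ascoli theorem, there are a smooth $\sigma$ and arbitrarily large times $T$ with $|R(\cdot,T)-X(T)-\sigma|\le\delta/4$. Fix such a large $T>\max\{K\ell^2,T_\sigma\}$. At $t=T$ we have
\begin{align*}
u&>(1-\delta)\Phi(\xi_0+\delta)&&\text{on }\{\xi_0\le b-\delta/2\},\\
u&<(1+\delta)\Phi(\xi_0-\delta)&&\text{on }\{\xi_0\le b+3\delta/4\},\\
u&=0&&\text{on }\Omega:=\{\xi_0\ge b+\delta/2\}.
\end{align*}
The two strict inequalities hold on compact sets. They persist for $m$ near $m_0$, by (P2) and Lemmas \ref{lem:basic} and \ref{lem:chi}.

By (P1), $u$ vanishes on $\Omega\times[0,T]$. By \eqref{eq:planar} with $\lambda=1$, for $m$ near $m_0$ the function $u_m(\cdot,1)$ vanishes on $\Omega$, and $u_m(\cdot,T)$ is supported in a fixed ball. Then (P2) and \eqref{eq:block} give $u_m(\cdot,T)=0$ on $\{\xi_0\ge b+3\delta/4\}$. So \eqref{eq:entry} holds with $t_1=T$ for all $m$ near $m_0$.

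\subsection{The case $m_0=1$}
In Steps 1--3 we take $m=1$, and write $u=u_1$ and $\bar\xi=r-X_1(t)$.

\textsc{Step 1: rough bounds.} Take the barriers of Proposition \ref{prop:early} with $\sigma=0$, with $\delta_0$ in place of $\delta$, and with $T=T_0$. Choose $t_0$ such that $u(\cdot,t_0)\le1+A_2\delta_0/2$. By \eqref{eq:planar}, $u(\cdot,t_0)\le Ce^{-5r}$. For large $T_0\geq t_0$, the function $w^+(\cdot,T_0)$ is close to $1+A_2\delta_0$ when $r\le T_0$, and is at least $c_0e^{-3r}$ when $T_0\le r\le10T_0$. So $w^+$ lies above a time translate of $u$.

Next, $w^-(\cdot,T_0)\le\min\{1-A_2\delta_0,Ce^{-r^2/5T_0}\}$. By (P1) and comparison with the heat equation over a time $2T_0$, we have $u\ge c_0e^{-r^2/6T_0}$ for all large $t$. Since $u\to1$ locally uniformly, a time translate of $u$ lies above $w^-$.

As $\omega\log t\to0$, we conclude that, as $t\to\infty$,
\begin{equation}\label{eq:rough}
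\begin{aligned}
u&\ge(1-o(1))\,\Phi_1\big(\bar\xi+(\tfrac14+o(1))\bar\xi_+^{\,2}/t+C\big)&&\text{in }\R^N,\\
u&\le(1+o(1))\,\Phi_1\big(\bar\xi+(\tfrac14-o(1))\bar\xi_+^{\,2}/t-C\big)&&\text{for }r\le10t.
\end{aligned}
\end{equation}

\textsc{Step 2: the diffusive scale.} For $y,\tau>0$ put
\[
f_T(y,\theta,\tau)=T\,t^{(N-1)/2}e^{r-2t}u(r\theta,t),\qquad t=T\tau,\quad r=2t+\sqrt T\,y.
\]
By \eqref{eq:tail1} and \eqref{eq:rough}, as $T\to\infty$ the function $f_T$ lies, on compact sets, between two fixed positive multiples of $y\tau^{-3/2}e^{-y^2/4\tau}$. On compact sets it satisfies
\[
\partial_\tau f_T=\partial_y^2f_T+Tr^{-2}\Delta_\theta f_T+o(1)\partial_yf_T+o(1)f_T.
\]
After the angular variables are stretched by $\sqrt T$, this equation is uniformly parabolic. So $f_T$ is equicontinuous in $(y,\tau)$. By (P4),
\[
f_T\big(y+2R_0|\theta-\theta'|/\sqrt T,\theta',\tau\big)\le e^{2R_0|\theta-\theta'|}f_T(y,\theta,\tau).
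\]
Hence $f_{T_n}\to f$ locally uniformly along a sequence $T_n\to\infty$, and the limit does not depend on the stretched variables. Thus $f_\tau=f_{yy}$ for each $\theta$.

The function $f/y$ is then a positive radial solution of the heat equation in $\R^3$, bounded by a multiple of the heat kernel. By Widder's representation theorem it is a multiple of that kernel. So $f=A_0e^{\sigma_0(\theta)}y\tau^{-3/2}e^{-y^2/4\tau}$ with $\sigma_0$ continuous. In other words,
\begin{equation}\label{eq:middle}
u=\Phi_1\big(\bar\xi-\sigma_0(\theta)+\bar\xi^{\,2}/4t+o(1)\big)\quad\text{at }t=T_n,
\end{equation}
uniformly for $\bar\xi/\sqrt t$ in compact subsets of $(0,\infty)$.

\textsc{Step 3: choice of the barriers.} By Lemma \ref{lem:h}(ii), fix $K'\ge K$ such that
\begin{equation}\label{eq:K'}
H(y,K')\le\tfrac\delta4(1+y^4)\quad\text{for all }y\ge0.
\end{equation}
From now on $w^\pm$ are the barriers of Proposition \ref{prop:early} with parameters $K'$, $\delta'$, $\sigma$ and $T=T_n$. We take $\delta'$ so small that $A_3\delta'\le\delta/4$ and that $A_3\delta'$ is small compared with $\varrho$. We take $\sigma$ smooth with $|\sigma-\sigma_0|\le\delta'/4$.

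For $m=1$, $t=T$ and $r\geq1$, the argument of the barriers is
\[
z=\bar\xi-\sigma+Y^2/4\mp\delta'\tilde V,\qquad\tilde V=Y^2+\tfrac12\log T-\Lambda(\xi)\ge\tfrac12(1+Y^2),
\]
where $Y=\bar\xi_+/\sqrt T+o(1)$. Note that $\tilde V$ is large when $Y$ is small and $T$ is large. So, for $Y$ outside a fixed compact subset of $(0,\infty)$, the term $\delta'\tilde V$ dominates the errors in \eqref{eq:rough}. On that compact set we use \eqref{eq:middle}. For large $n$ we obtain
\begin{equation}\label{eq:order}
w^-<u\ \text{ in }\R^N,\qquad u<w^+\ \text{ for }r\le10T,\qquad\text{at }t=T.
\end{equation}
We now fix such a time $T$.

\textsc{Step 4: perturbing the exponent.} By (P2) and Sections \ref{s:waves} and \ref{s:kernel}, the inequalities \eqref{eq:order} persist on any given ball for $m$ close to $1$. It remains to show that $w^-\le u_m$ at $t=T$ outside a ball that does not depend on $m$.

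For large $r$, Lemma \ref{lem:h} gives $z\ge(1+3\delta')r^2/4T$. For large $z<b$ and $m$ near $1$, \eqref{eq:Bbound} gives $\int_0^zj\ge(1-\delta'/2)z$. Hence
\[
w^-(x,T)\le\Pi^{-1}\big(-(1+2\delta')r^2/4T\big)\quad\text{for large }r.
\]
Let $t_0=\delta'T/4$ and $R^2=4NT/\delta'$. By \eqref{eq:pressure}, for $m\le2$ and $a\geq0$ the function
\[
\Pi^{-1}\Big(-a-\frac{(1+\delta')r^2}{4(t-t_0)}\Big)
\]
is a subsolution in $\{r>R,\ t_0<t\le T\}$, and it vanishes at $t=t_0$. By (P2) and the positivity of $u_1$, it lies below $u_m$ on $\{r=R\}$ for a suitable $a$ and all $m$ near $1$. So it lies below $u_m$ throughout. Since $(1+\delta')/(1-\delta'/4)<1+2\delta'$, the required inequality follows.

The comparison principle now yields, for all $m$ near $1$ and $T\le t\le K'\ell^2$,
\begin{equation}\label{eq:trap}
w^-\le u_m\ \text{ in }\R^N,\qquad u_m\le w^+\ \text{ for }r\le10t.
\end{equation}
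As $t\to\infty$ we have $\gamma\to1$, and $z=\xi_0\mp A_3\delta'+o(1)$ on bounded sets of $\xi_0$, uniformly in $m$. With \eqref{eq:far} and the monotonicity of $z$, this gives $|u_m-\Phi_m(\xi_0)|\le\varrho$ for $T_*\le t\le K'\ell^2$, with $T_*$ independent of $m$. For $m=1$ this covers all large times.

\textsc{Step 5: passing to the second pair of barriers.} Let $t_1=K'\ell^2$ and let $m\to1^+$. Then $\omega(t_1)\log t_1\to0$. By Lemma \ref{lem:h}, $h\ge\max\{0,Y^2/8-C\}$, so $h-\omega Y^2\ge-o(1)$. Together with \eqref{eq:K'}, this shows that at $t=t_1$,
\[
z\ge\xi_0-\tfrac\delta4-o(1)\ \text{ for }w^+,\qquad z\le\xi_0+\big(\tfrac\delta2+o(1)\big)\big(1+(\xi_0/\ell)_+^4\big)\ \text{ for }w^-.
\]
So \eqref{eq:trap} gives \eqref{eq:entry}, except for the upper bound in $\{r\ge10t_1\}$. There it follows from \eqref{eq:far}, because $\Phi(z)\ge\Pi^{-1}(\Pi(1/2)-cz)$ for $z\ge0$, and $c\to2<12/5$.

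Proposition \ref{prop:late} now covers all $t\ge t_1$, and it gives the assertion on the free boundary. This completes the proof of Proposition \ref{prop:local}.\qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:fb} and of Corollary \ref{cor}}
Since $g\le C$, we have $|\Phi_m'|\ge c_0$ where $1/4\le\Phi_m\le3/4$. So, for small $\varrho$, Proposition \ref{prop:local} implies
\[
|R_m(\theta,t)-X_m(t)-\sigma(\theta)|\le C\varrho\quad\text{for }m\in I,\ t\ge T_*.
\]
Taking $m=m_0$ and letting $\varrho\to0$, we see that $R_{m_0}(\cdot,t)-X_{m_0}(t)$ is uniformly Cauchy. Its limit $s_{m_0}$ is Lipschitz by (P4). This defines $s_m$ for every $m\geq1$.

The same inequality then gives $|s_m-\sigma|\le C\varrho$ for $m\in I$. Hence $s$ is continuous. As the profiles $\Phi_m$ are equicontinuous, we may replace $\sigma$ by $s_m$ in Proposition \ref{prop:local}, at a cost that vanishes with $\varrho$. Covering $[1,M]$ by finitely many neighbourhoods $I$ proves Theorem \ref{thm:main} and the first part of Theorem \ref{thm:fb}.

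Now let $1\le t\le1/(20\ep)$ and $\ep\to0$. By \eqref{eq:planar} with $\lambda=5$, the support of $u_m(\cdot,t)$ lies in $\{r\le(0.46+o(1))/\ep\}$. On the other hand $X_m(t)+s_m\ge-C$, and $b_m\ge(0.5-o(1))/\ep$ by Lemma \ref{lem:basic}. This proves the second part of Theorem \ref{thm:fb}.

We have shown that $R_m-X_m-s_m\to0$ uniformly in $m\in[1,M]$ and $\theta$, and that $s_m\to s_1$ as $m\to1$. Part (ii) of the corollary follows at once from \eqref{eq:X}. In the regime of part (i), \eqref{eq:speed} gives $c_mt+a_1\ep^{2/3}t=2t+o(1)$, and Lemma \ref{lem:chi} gives $\kappa_m\log t=\frac12\log t+o(1)$. Inserting \eqref{eq:P} into \eqref{eq:X} completes the proof.\qed

\subsection{Remarks}
Since $\mathbb E\mathcal A=\sqrt{\pi/8}$, the transition term in Corollary \ref{cor}(i) behaves like $-\frac{\sqrt\pi}2(m-1)t^{3/2}$ while this quantity is small. This is the first effect of the nonlinear diffusion on the position of the front.

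The proof identifies $s_m$ by compactness, so it gives no rate of convergence in Theorem \ref{thm:main}. It also does not describe the free boundary when $(m-1)t$ is of order one. In that regime we expect the Hamilton--Jacobi limit of Aronson and V\'azquez \cite{ArV} to govern its motion to leading order.

\end{document}
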